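\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bK}{\breve{K}}
\newcommand{\bO}{\breve{O}}
\newcommand{\kb}{\bar{k}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\theoremname}{testing}
\newtheorem{namedTheorem}[subsection]{\theoremname}
\newenvironment{named}[1]{\renewcommand\theoremname{#1}
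\begin{namedTheorem}}
{\end{namedTheorem}}

\begin{document}

\title{An effective Ax-Kochen theorem with exponent $d^{2+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a form of degree $d$ in more than $d^2$ variables over a $p$-adic field has a nontrivial zero once the residue field has more than $\exp(400\,d^2(\log d)^2)$ elements. Nothing is assumed about $p$ or about the ramification, and a similar bound holds for systems of forms. Instead of a transfer principle, the proof uses dimension counts in spaces of $p$-adic polynomial paths.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Ax and Kochen \cite{AxKochen}, forms of degree $d$ in more than $d^2$ variables over $\Q_p$ have nontrivial zeros when $p$ is large in terms of $d$. Our aim is to prove the following explicit and uniform version.

\begin{theorem} \textbf{\emph{Effective Ax-Kochen Theorem.}}
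\label{TheoremForms}
Let $K$ be a finite extension of $\Q_p$ whose residue field has $q$ elements, and let $d\geq 4$. If
$$ q > \exp\left(400\, d^2 (\log d)^2\right), $$
then every form over $K$ of degree $d$ in more than $d^2$ variables has a nontrivial zero over $K$.
\end{theorem}

For $d\leq 3$ it is classical that no condition on $q$ is needed (see \cite{HB-survey}), while for $d=4$ Terjanian \cite{Terjanian} found a counterexample over $\Q_2$. Theorem \ref{TheoremForms} is a special case of the next result.

\begin{theorem} \textbf{\emph{Systems of forms.}}
\label{TheoremSystems}
Let $K$ and $q$ be as above, let $d_1,\dots,d_l$ be positive integers, and put $n=1+d_1^2+\dots+d_l^2$. If
$$ q > \exp\left(90\, n (\log n)^2\right), $$
then any forms over $K$ of degrees $d_1,\dots,d_l$, in at least $n$ variables, have a nontrivial common zero over $K$.
\end{theorem}

Since only the cardinality of the residue field matters, the theorem also gives information when $q$ is small.

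\begin{corollary} \label{CorollaryExtensions}
Let $K$ be any finite extension of $\Q_p$. Forms as in Theorem \ref{TheoremSystems} have a nontrivial common zero over each finite extension of $K$ of residue degree at least $130\,n(\log n)^2$.
\end{corollary}

Using two unramified extensions of consecutive degrees, one gets an explicit form of the conjecture of Kato and Kuzumaki \cite{KatoKuzumaki} that the hypersurfaces of Theorem \ref{TheoremForms} carry a zero-cycle of degree one, for every $q$.

The original proof of the Ax-Kochen Theorem is model theoretic, and deduces it from the corresponding fact over $\mathbb{F}_p((t))$. Denef \cite{Denef} obtained this transfer by geometric means, from weak toroidalization. Neither paper gives a bound. Brown \cite{Brown} made the transfer effective, and showed that for $\Q_p$ it is enough to have
$$ p > 2\uparrow(2\uparrow(2\uparrow(2\uparrow(2\uparrow(d\uparrow(11\uparrow 4d)))))), $$
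where $a\uparrow b=a^b$. As far as we know this is still the best published bound for general $d$. Transfer arguments require the residue characteristic to be large. Conditions on $q$ alone were obtained for $d=5,7,11$ by Birch, Laxton and Lewis \cite{BirchLewis,LaxtonLewis} (see \cite{BeneishKeyes} for recent bounds), and for systems of $l$ quadratic forms by Heath-Brown \cite{HB-quadratic}, who needs $q>(2l)^l$. He asked in \cite{HB-survey} whether such a condition suffices for systems of cubic forms. Theorem \ref{TheoremSystems} shows that it does in all degrees, with an exponent whose order of magnitude differs from Heath-Brown's by one logarithm. We do not obtain a bound that is polynomial in $d$; see Remark \ref{RemarkLimits}.

Our proof has two parts. The Boundedness Theorem \ref{TheoremBoundedness}, valid for all $q$, produces an unramified valuation on a rational function field at which the forms are very small. Its residue field is geometrically integral and has a transcendence basis coming from polynomials of controlled degrees. The Lifting Theorem \ref{TheoremLifting} approximates any such valuation by a $K$-rational point. It needs $q$ to exceed only a fixed power of the product of those degrees, even if the basis is not separating. This is what leads to the exponent $d^{2+o(1)}$.

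Several ideas are borrowed from other settings. Koll\'ar \cite{Kollar} used the singularities of pairs to find geometrically irreducible subvarieties of Fano hypersurfaces in characteristic zero. Our centers imitate Kawamata's minimal log canonical centers \cite{Kawamata} and the splitting prime of Aberbach and Enescu \cite{AberbachEnescu}. We define them through codimensions of spaces of jets, as suggested by Musta\c{t}\u{a}'s formula for the log canonical threshold \cite{Mustata}, using Greenberg's coordinates \cite{Greenberg}. Letting two points of a line collide is the fusion construction of Beilinson and Drinfeld \cite{BD}. The determinants of section \ref{SectionDeterminants} are modelled on the method of Bombieri and Pila \cite{BombieriPila} and on the invariants of Berman and of Fujita and Odaka (see \cite{FujitaOdaka}). That lower bounds for thresholds and volume force boundedness is known for complex Fano varieties by work of Jiang \cite{Jiang}. In \ref{StepModel} we use Okounkov's method of leading exponents \cite{Okounkov}.

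Here is the plan. Section \ref{SectionPaths} introduces families of paths, and section \ref{SectionCollision} shows how two families can be merged. In section \ref{SectionCenters} we use this to attach an irreducible center to each boundary, and we bound its codimension. Section \ref{SectionDeterminants} contains two estimates for thresholds of determinants. The Boundedness Theorem is proved in section \ref{SectionBoundedness}. The Lifting Theorem is proved in section \ref{SectionLifting}, which can be read independently. The results stated above are deduced in section \ref{SectionZeros}.

\subsection{Terminology and notation}
Throughout, $K$ is a finite extension of $\Q_p$, with valuation ring $O$, uniformizer $\pi$, and residue field $k$ of cardinality $q$. We write $\bK$ for the completion of its maximal unramified extension, $\bO$ for the valuation ring of $\bK$, and $\kb$ for its residue field. The valuation $v$ on $\bK$ is normalized by $v(\pi)=1$, and $[\tau]\in\bO$ is the Teichm\"uller representative of $\tau\in\kb$. A \emph{cone} in $\kb^N$ is a nonempty subset stable under scalar multiplication. The codimension of a closed set is the least codimension of an irreducible component. Logarithms are natural.

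A valuation $w$ on $K(X)=K(X_1,\dots,X_r)$ is called \emph{split} if it extends $v$, has value group $\Z$, and has a residue field $\kappa$ for which $\kb\otimes_k\kappa$ is a field. The residue of an element $f$ with $w(f)\geq0$ is written $\bar f$. \emph{Residual parameters} for $w$ are polynomials $t_1,\dots,t_r\in K[X]$ with $w(t_j)=0$ whose residues are algebraically independent over $k$.

\section{Families of paths} \label{SectionPaths}

In sections \ref{SectionPaths} to \ref{SectionDeterminants}, $n$ is any positive integer, and forms are in the variables $x_1,\dots,x_n$.

\subsection{Digits}
A function on $\kb^N$ is a \emph{perfect polynomial} if its $p^i$-th power is a polynomial for some $i$. Its zero set is Zariski closed, and Krull's principal ideal theorem applies to it. A map given by perfect polynomials is Zariski continuous.

Each element of $\bO$ is uniquely a sum $\sum_{j\geq0}[a_j]\pi^j$, and we call the $a_j\in\kb$ its \emph{digits}. The first $M$ digits identify $\bO/\pi^M$ with $\kb^M$. The ring operations are then given by perfect polynomials (see \cite[section 1.2]{FF}), and multiplication by $[\tau]$ becomes scalar multiplication by $\tau$. A \emph{digit function of level} $M$ is a function $\bO^n\to\kb$ given by a perfect polynomial on $(\bO/\pi^M)^n=\kb^{nM}$.

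\begin{named}{Definition} \rm
A \emph{path} is an element of $\bO[s]^n$. For $M,L\geq1$ put
$$\cP_{M,L}=\left(\bO[s]/(\pi^M,s^L)\right)^n=\kb^{nML}.$$
A \emph{family} is the set of all paths whose image in some $\cP_{M,L}$ lies in a given closed cone. Its codimension and its irreducible components are those of the cone. They do not change when $M$ and $L$ are increased, and we often identify a family with its image in $\cP_{M,L}$ for large $M$ and $L$.
\end{named}

Note that the irreducible components of a family are families, and that every family contains the zero path.

\subsection{Orders}
For $f\in\bK[s]$, let $\ord f$ be the least $i$ such that the coefficient of $s^i$ in $f$ is not in $\pi\bO$, or $\infty$ if there is none. Thus, for $f\in\bO[s]$, the order of vanishing of $f \bmod \pi^M$ at $s=0$ is $\ord(\pi^{1-M}f)$.

A \emph{multiform} is a polynomial $P$ over $\bK$ in some number $\mu\geq1$ of blocks of $n$ variables, which is homogeneous in each block. Its total degree is denoted by $\deg P$. Forms are the multiforms with one block. The order of $P$ at paths $x^{(1)},\dots,x^{(\mu)}$ is $\ord P(x^{(1)},\dots,x^{(\mu)})$.

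For $\sigma\in\kb$ put $\xi(\sigma)=[1+\sigma]-1$. The order of a digit function $h$ at a path $x$ is the order of vanishing at $\sigma=0$ of the perfect polynomial $h(x(\xi(\sigma)))$. It lies in $\Z[1/p]\cup\{\infty\}$.

Multiforms and digit functions are both called \emph{test functions}. For a test function $\phi$ and a family $C$, we denote by $\ord_C\phi$ the infimum of the orders of $\phi$ at paths, or tuples of paths, taken from $C$.

If $z:\kb\to\bO$ is a map whose digits are perfect polynomials, let $o_M(z)$ be the least order of vanishing at $0$ of its first $M$ digits.

\begin{lemma} \label{LemmaComparison}
For each $M\geq 1$ there is a constant $c$, with $0<c\leq1$, such that for all $f\in\bO[s]$
$$ c\,\ord(\pi^{1-M}f)\ \leq\ o_M(f\circ\xi)\ \leq\ c^{-M}\ord(\pi^{1-M}f). $$
\end{lemma}

\emph{Proof}. For $b\geq0$ in $\Z[1/p]$, the inequality $o_j(z)\geq b$ means that $z\equiv[\sigma^b]z' \bmod \pi^j$ for a map $z'$ of the same kind. Hence $o_j(z\pm z')\geq\min(o_j(z),o_j(z'))$ and $o_j(zz')\geq o_j(z)+o_j(z')$. Put $c=o_M(\xi)$. We have $0<c\leq1$, since $\xi(0)=0$ and the first digit of $\xi$ is $\sigma$. The left inequality follows.

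For the other one, we show by induction on $j\leq M$ that $o_j(f\circ\xi)\geq b$ implies $\ord(\pi^{1-j}f)\geq c^jb$. For $j=0$ there is nothing to prove. For $j\geq1$, reduction modulo $\pi$ shows that $f=s^{\lceil b\rceil}f_1+\pi f_2$ with $f_1,f_2\in\bO[s]$. Then $o_{j-1}(f_2\circ\xi)=o_j(\pi f_2\circ\xi)\geq cb$. So $\ord(\pi^{2-j}f_2)\geq c^jb$ by induction, and this gives the claim. $\square$

\begin{lemma} \label{LemmaClosed}
Let $\phi$ be a test function and $b$ a real number. For large $M$ and $L$, the condition that $\phi$ have order at least $b$ depends only on the images of the paths in $\cP_{M,L}$, and it is a closed condition on these.
\end{lemma}

\emph{Proof}. For a multiform $P$, take $L\geq b$ and $M$ such that $\pi^{M-1}P$ has coefficients in $\bO$. Let $h$ be a digit function of level $M$. The difference $h(y+z)-h(y)$ is a perfect polynomial in the digits of $y$ and $z$ which vanishes for $z=0$. So there is a $c'>0$ such that each of its monomials contains a digit of $z$ with exponent at least $c'$. By Lemma \ref{LemmaComparison}, changing $x$ modulo $(\pi^M,s^L)$ therefore changes $h(x(\xi(\sigma)))$ by terms of order at least $cc'L$. Finally, for $x$ of degree less than $L$, the function $h(x(\xi(\sigma)))$ is a perfect polynomial in $\sigma$ and the digits of the coefficients of $x$. This gives closedness. $\square$

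\section{The Collision Lemma} \label{SectionCollision}

We begin with a standard fact about flat limits.

\begin{lemma} \label{LemmaLimit}
Let $U\subset\A^1=\kb$ be open and dense, and let $\tau_0\in\kb$. Let $W$ be a closed subset of $\kb^N\times U$ whose fibers $W_\tau$ are cones of codimension at most $e$. Then there is a closed cone $W_*\subset\kb^N$, of codimension at most $e$, with the following property. For any $\mu\geq1$, each closed subset of $(\kb^N)^\mu\times\A^1$ that contains $W_\tau^\mu\times\{\tau\}$ for all $\tau\in U$ also contains $W_*^\mu\times\{\tau_0\}$.
\end{lemma}

\emph{Proof}. Some irreducible component of $W$ dominates $U$ and has dimension at least $N-e+1$. Let $W'$ be its closure in $\kb^N\times\A^1$, with the reduced structure. It is stable under scalar multiplication, hence contains $\{0\}\times\A^1$. So its fiber $W_*$ over $\tau_0$ is a cone of codimension at most $e$. Since $W'$ is flat over $\A^1$, so is its $\mu$-fold fiber product. Therefore the part of this product above $U$ is dense in it. $\square$

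\begin{named}{Collision Lemma} \label{LemmaCollision}
Let $C,C'$ be families and $\phi_1,\dots,\phi_j$ test functions. Let $b_i\leq\ord_C\phi_i$ and $b'_i\leq\ord_{C'}\phi_i$ be nonnegative real numbers. Then there is a family $C''$ with
$$\codim C''\leq\codim C+\codim C'$$
and $\ord_{C''}\phi_i\geq b_i+b'_i$ for $i=1,\dots,j$.
\end{named}

\emph{Proof}. Take $M$ and $L$ so large that $C$ and $C'$ come from $\cP_{M,L}$, that Lemma \ref{LemmaClosed} applies to each pair $\phi_i$, $b_i+b_i'$, and that $\pi^{M-1}\phi_i$ has coefficients in $\bO$ whenever $\phi_i$ is a multiform. Regard the elements of $\cP_{M,L}$ as tuples of polynomials of degree less than $L$ over $\bO/\pi^M$. For $\tau\neq0,1$ put $\theta_\tau(s)=[\tau](1+s)-1$. The map $x\mapsto x\circ\theta_\tau$ is a homeomorphism of $\cP_{M,L}$ which commutes with scalars. Hence
$$ W_\tau=\{x\in C \;|\; x\circ\theta_\tau\in C'\} $$
is an intersection of two closed cones in an affine space, and has codimension at most $\codim C+\codim C'$. Let $C''$ be the family given by Lemma \ref{LemmaLimit} with $\tau_0=1$. We check the orders, dropping the index $i$.

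Let $\phi=P$ be a multiform. We may suppose that $b$ and $b'$ are integers. For $x^{(1)},\dots,x^{(\mu)}\in W_\tau$, the polynomial $(\pi^{M-1}P)(x^{(1)},\dots,x^{(\mu)})$ over $\bO/\pi^M$ is divisible by $s^b$ and by $(s+1-[\tau])^{b'}$. As $1-[\tau]$ is a unit, it is divisible by their product. Divisibility by this monic polynomial is a closed condition on $x^{(1)},\dots,x^{(\mu)}$ and $\tau\in\A^1$. At $\tau=1$ it gives $\ord_{C''}P\geq b+b'$.

Let $\phi=h$ be a digit function. We have $\theta_\tau(\xi(\sigma))=\xi(\tau-1+\tau\sigma)$. So for $x\in W_\tau$ the function $h(x(\xi(\sigma)))$ vanishes to order at least $b$ at $\sigma=0$, and to order at least $b'$ at $\sigma=\tau-1$. Choose $a$ such that its $p^a$-th power is a polynomial in $\sigma$ and $x$. This power is divisible by $\sigma^{\lceil p^ab\rceil}(\sigma+1-\tau)^{\lceil p^ab'\rceil}$, and we conclude as before. $\square$

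\section{Boundaries and their centers} \label{SectionCenters}

\begin{named}{Definition} \rm
A \emph{boundary} is a finite formal sum $\Delta=\sum\lambda_iP_i$, with real $\lambda_i>0$ and multiforms $P_i$ having coefficients in $K$, such that
$$ a(C):=\codim C-\sum\lambda_i\ord_CP_i\ \geq\ 0 $$
for every family $C$. Its \emph{degree} is $\deg\Delta=\sum\lambda_i\deg P_i$. The \emph{threshold} $\lambda(\phi)\in[0,\infty]$ of a test function $\phi$ is the supremum of all $\lambda\geq0$ such that $\lambda\ord_C\phi\leq a(C)$ for every family $C$, where $0\cdot\infty=0$. We call $\phi$ \emph{null} for $\Delta$ if $\lambda(\phi)=0$.
\end{named}

The empty sum is a boundary. If $P$ is a multiform over $K$ with $0<\lambda(P)<\infty$, then $\Delta+\lambda(P)P$ is again a boundary, and we say that it is obtained by \emph{adding} $P$. For the new boundary $P$ is null, and so is every test function that was null for $\Delta$.

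Fix a boundary $\Delta$. We will use without comment that for families $C'\subset C$ one has $a(C')\leq a(C)+\codim C'-\codim C$.

\begin{lemma} \label{LemmaSimultaneous}
Let $\phi_1,\dots,\phi_j$ be test functions with $\sum\lambda(\phi_i)<\eta$. For each large enough integer $N$ there is an irreducible family $C$ with $a(C)\leq\eta N$ and $\ord_C\phi_i\geq N$ for all $i$.
\end{lemma}

\emph{Proof}. Choose $\eta_i>\lambda(\phi_i)$ with $\sum\eta_i<\eta$. There are families $C_i$ and real numbers $b_i$ with $0<b_i\leq\ord_{C_i}\phi_i$ and $a(C_i)\leq\eta_ib_i$. Merge $\lceil N/b_i\rceil$ copies of each $C_i$ by the Collision Lemma, keeping track of the $\phi_i$ and of the multiforms in $\Delta$. The resulting family has the required orders, and $a(C)\leq N\sum\eta_i+\sum a(C_i)$. Now pass to an irreducible component of least codimension. $\square$

\begin{lemma} \label{LemmaPrime}
The null digit functions of level $M$ form a prime ideal, and thus are the functions vanishing on a nonempty irreducible closed set $Z_M\subset(\bO/\pi^M)^n$. For $j\leq M$, a form $g$ over $\bO$ vanishes modulo $\pi^j$ on $Z_M$ if and only if $\pi^{1-j}g$ is null.
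\end{lemma}

\emph{Proof}. Multiples of null functions are null, sums are null by Lemma \ref{LemmaSimultaneous}, and $1$ is not null. Suppose that $hh'$ is null. For any $\eta>0$ there are $N>0$ and an irreducible $C$ with $\ord_C(hh')\geq N$ and $a(C)\leq\eta N$. By Lemma \ref{LemmaClosed} and irreducibility, $\ord_Ch$ or $\ord_Ch'$ is at least $N/2$. Hence $\min(\lambda(h),\lambda(h'))\leq2\eta$. This proves primality.

By Lemmas \ref{LemmaComparison} and \ref{LemmaSimultaneous}, $\pi^{1-j}g$ is null exactly when the first $j$ digits of $g$ are null digit functions. This is the second assertion. $\square$

\begin{lemma} \label{LemmaOneEquation}
Let $g$ be a form of positive degree such that $\pi g$ is null. Then $\lambda(g)\leq1$.
\end{lemma}

\emph{Proof}. Let $\eta>0$, and take $C$ with $\ord_C(\pi g)\geq N$ and $a(C)\leq\eta N$. For $x\in C$ the first $N$ coefficients of $g(x)$ lie in $\bO$. The vanishing of their residues is given by $N$ equations, which hold at $x=0$. They define a family $C'\subset C$ with $\ord_{C'}g\geq N$ and $a(C')\leq(1+\eta)N$. $\square$

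\medskip
The next lemma plays the role that the Chevalley-Warning Theorem has in equal characteristic.

\begin{lemma} \textbf{\emph{Codimension estimate.}} \label{LemmaCodim}
For all $M$ we have $\codim Z_M\leq\deg\Delta$.
\end{lemma}

\emph{Proof}. Suppose first that $Z_M=\{0\}$, so that all $\pi^{1-M}x_i$ are null. Let $\eta>0$. For some $N>0$ there is a family $C$, with $a(C)\leq\eta N$, whose members vanish modulo $(\pi^M,s^N)$. Let it come from $\cP_{M',L}$, with $M'\geq M$ and $L>N$. Divisibility by $s^N$ is then defined in $C\subset\cP_{M',L}$ by $n(M'-M)N$ equations, and in all of $\cP_{M',L}$ it has codimension $nM'N$. Hence the family $C'=\{y\;|\;s^Ny\in C\}$ satisfies
$$\codim C'\leq\codim C-nMN.$$
Moreover $\ord_{C'}P\geq\ord_CP-N\deg P$ for each multiform $P$. So
$$0\leq a(C')\leq(\eta-nM+\deg\Delta)N,$$
and therefore $nM\leq\deg\Delta$.

In general we use induction on $\dim Z_M$, for fixed $M$ and all boundaries. If $Z_M\neq\{0\}$, there are $i$ and $j<M$ such that $x_i$ vanishes on $Z_M$ modulo $\pi^j$ but not modulo $\pi^{j+1}$. By Lemmas \ref{LemmaPrime} and \ref{LemmaOneEquation}, $g=\pi^{-j}x_i$ satisfies $0<\lambda(g)\leq1$. Adding $g$ replaces $Z_M$ by a nonempty proper closed subset $Z_M'$, and raises the degree by at most $1$. Thus $\codim Z_M+1\leq\codim Z'_M\leq\deg\Delta+1$. $\square$

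\subsection{The center and its valuation} \label{SubsectionCenter}
The set $Z_{M+1}$ lies in the inverse image of $Z_M$. Both are irreducible, so by Lemma \ref{LemmaCodim} they are equal for large $M$. Hence the inverse image $Z\subset\bO^n$ of $Z_M$ and the number $\codim Z:=\codim Z_M$ do not depend on $M$ for large $M$. We call $Z$ the \emph{center} of $\Delta$. Adding a multiform to $\Delta$ either leaves the center unchanged, or replaces it by a subset of larger codimension.

For $g\in\bK[x_1,\dots,x_n]$ put
$$ w(g)=\min_{z\in Z}v(g(z)). $$
This is an integer if $g\neq0$, because $Z$ contains a ball. The minimum is attained on a nonempty open subset of the irreducible set $Z_M$, for large $M$. Therefore $w$ is a valuation. By Lemma \ref{LemmaPrime},
\begin{equation} \label{EqNull}
\text{a form $g$ is null if and only if $w(g)\geq1$.}
\end{equation}

Let $\Lambda_D$ be the set of forms $g$ of degree $D$ over $\bK$ with $w(g)\geq0$. As $Z$ is bounded and contains a ball, $\Lambda_D$ is a lattice over $\bO$, of rank $\mu_D=\binom{D+n-1}{n-1}$. Put $R_D=\Lambda_D/\pi\Lambda_D$. Since $w$ is a valuation with values in $\Z$, the graded $\kb$-algebra $R=\bigoplus_DR_D$ is an integral domain.

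The Frobenius automorphism of $\bK$ over $K$ raises digits to the $q$-th power. It permutes the families and preserves $a$, because $\Delta$ has coefficients in $K$. By \eqref{EqNull} it preserves $\Lambda_D$. Like any lattice, $\Lambda_D$ has a basis over a finite unramified extension of $K$. So, by Galois descent, \emph{it has a basis of forms over $K$}.

\section{Thresholds of determinants} \label{SectionDeterminants}

We keep the notation of \ref{SubsectionCenter}. Let $D\geq1$, put $\mu=\mu_D$, and let $g_1,\dots,g_\mu$ be any basis of $\Lambda_D$ consisting of forms over $K$. Then
$$ P_D=\det\left(g_i(x^{(j)})\right)_{i,j=1,\dots,\mu} $$
is a multiform over $K$ of degree $D\mu_D$.

\begin{lemma} \label{LemmaDetPositive}
We have $\lambda(P_D)>0$.
\end{lemma}

\emph{Proof}. We first find an $\eta_0>0$ such that
\begin{equation} \label{EqUniform}
\lambda(g)\geq\eta_0 \quad\text{for all } g\in\Lambda_D\setminus\pi\Lambda_D .
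\end{equation}
Let $V_\eta\subset R_D$ be spanned by the classes of the $g\in\Lambda_D$ with $\lambda(g)<\eta$. There is an $\eta_0>0$ such that $V_\eta=V_{\eta_0}$ for $0<\eta\leq\eta_0$. Suppose that the class of $g\in\Lambda_D$ lies in $V_{\eta_0}$. For each such $\eta$, the form $g$ is an $\bO$-linear combination of at most $\mu$ forms of threshold less than $\eta$ and one element of $\pi\Lambda_D$, which is null. Lemma \ref{LemmaSimultaneous} gives $\lambda(g)\leq\mu\eta$. So $g$ is null, and $g\in\pi\Lambda_D$ by \eqref{EqNull}. This proves \eqref{EqUniform}.

Assume that $P_D$ is null. Then there are an integer $N>0$ and a family $C$, with $a(C)<\eta_0N$, on which $P_D$ and all $\pi g_i$ have order at least $\mu N$. For $x\in C$, the vector $(g_1(x),\dots,g_\mu(x))$ has a reduction in $(\kb[s]/s^{\mu N})^\mu$, and any $\mu$ of these reductions have determinant zero. Consider the inverse image in $\kb[[s]]^\mu$ of the module they generate. It has colength at least $\mu N$, so one of its elementary divisors is divisible by $s^N$. Hence there are $c_1,\dots,c_\mu\in\bO[s]$, with some $c_i(0)$ a unit, such that
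$$\ord\sum c_i(s)\,g_i(x(s))\geq N \quad\text{for all }x\in C.$$

For $\tau\neq0$ let $W_\tau=\{x([\tau]s)\;|\;x\in C\}$. This family has the same codimension as $C$, and each multiform has the same order on it as on $C$. Its members $x$ satisfy $\ord\sum c_i([\tau]s)\,g_i(x(s))\geq N$. This is a closed condition on $(x,\tau)\in\cP_{M,L}\times\A^1$, for large $M$ and $L$. Lemma \ref{LemmaLimit}, with $\tau_0=0$, yields a family $C_0$ with $a(C_0)\leq a(C)<\eta_0N$ on which $g=\sum c_i(0)g_i$ has order at least $N$. This contradicts \eqref{EqUniform}. $\square$

\begin{lemma} \label{LemmaDetUpper}
Let $R'$ be the subalgebra of $R$ generated by $R_1,\dots,R_D$, let $Y=\Spec R'$, and let $\Sigma$ be a positive integer. Assume that for each closed point $y$ in a dense open subset of $Y$, the space $R_D$ has a basis whose orders of vanishing at $y$ add up to at least $\Sigma$. Then $\lambda(P_D)\leq n/\Sigma$.
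\end{lemma}

\emph{Proof}. Let $z_1,\dots,z_e$ be the members of bases of $\Lambda_1,\dots,\Lambda_D$, including $g_1,\dots,g_\mu$. Their classes $\bar z_i$ generate $R'$. The growth of $\dim R_j$ shows that $\rho=\dim Y$ is at most $n$. After renumbering, $\bar z_1,\dots,\bar z_\rho$ is a separating transcendence basis of the function field of $Y$ over $\kb$.

\subsubsection{Vanishing along the diagonal}
The multiform $P_D$ induces a regular function $\bar P$ on $Y^\mu$. A change of basis of $R_D$ multiplies it by a nonzero constant. So $\bar P$ vanishes to order at least $\Sigma$ at $(y,\dots,y)$, for general $y$. The diagonal and $Y^\mu$ are both smooth at such points, and hence $\bar P$ has order at least $\Sigma$ at the generic point of the diagonal. The maximal ideal at that point is generated by the functions $\bar z_i^{(j)}-\bar z_i^{(1)}$, with $i\leq\rho$ and $j\leq\mu$. Let $\mathfrak{d}$ be the ideal that they generate on $Y^\mu$. Then
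\begin{equation} \label{EqDiagonal}
H\bar P\in\mathfrak{d}^\Sigma
\end{equation}
for some regular function $H$ on $Y^\mu$ whose restriction $h\in R'$ to the diagonal is nonzero.

Lift one nonzero homogeneous component of $h$ to a form $h_0\in\bO[z_1,\dots,z_e]$. It is not null. So there is a constant $c>0$ with $\ord_Ch_0\leq c\,a(C)$ for all families $C$.

\subsubsection{Jets on $Y$}
Take finitely many weighted homogeneous generators for the ideal of relations among the $\bar z_i$, and lift them to weighted homogeneous polynomials $Q_j$ over $\bO$. The forms $\pi z_i$ and $Q_j(z_1,\dots,z_e)$ are null by \eqref{EqNull}. Let $0<\eta<1/c$. By Lemma \ref{LemmaSimultaneous}, for large $N$ there is an irreducible family $C$, with $a(C)\leq\eta N$, on which all these forms have order at least $N\Sigma$. Each $x\in C$ then defines a homomorphism
$$ x^*:R'\to\kb[s]/(s^{N\Sigma}), $$
sending $\bar z_i$ to the reduction of $z_i(x)$.

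There is an $x_0\in C$ with $\ord h_0(x_0)\leq c\eta N<N$. Multiplying $x_0$ by $[\tau]$, for general $\tau$, prevents cancellation between the homogeneous components of $h$. So we may assume that the order $b$ of $x_0^*(h)$ is at most $c\eta N$.

\subsubsection{Fixing the jet}
Let $C_1$ consist of the $x\in C$ such that $x^*(\bar z_i)$ is congruent to $x_0^*(\bar z_i)$ modulo $s^N$ for $i\leq\rho$, and modulo $s^{b+1}$ for all $i$. It contains $x_0$, so its codimension in $C$ is at most $\rho N+e(b+1)$.

Evaluate \eqref{EqDiagonal} at any $\mu$ members of $C_1$. The ideal $\mathfrak{d}^\Sigma$ maps to zero. The image of $H$ is congruent to $x_0^*(h)$ modulo $s^{b+1}$, and thus has order $b$. Hence $P_D$ has order at least $N\Sigma-b$ at these paths.

Let $C_2\subset C$ be the closure of the union of the sets $[\tau]C_1$. It is a family. Because $P_D$ is homogeneous in each block, Lemma \ref{LemmaClosed} gives $\ord_{C_2}P_D\geq N\Sigma-b$. Therefore
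$$ \lambda(P_D)\,(N\Sigma-b)\ \leq\ a(C_2)\ \leq\ \eta N+nN+e(b+1). $$
Divide by $N$, let $N$ tend to infinity, and then let $\eta$ tend to zero. $\square$

\section{The Boundedness Theorem} \label{SectionBoundedness}

Let $F_1,\dots,F_l$ be forms over $O$ of positive degrees $d_1,\dots,d_l$, in exactly $n=1+\sum d_i^2$ variables. Assume that $n\geq3$, and put $r=n-1$. No condition on $q$ is imposed in this section.

\begin{named}{Boundedness Theorem} \label{TheoremBoundedness}
Let $m_0$ be a positive integer. After a permutation of the variables, there exists a split valuation $w$ on $K(X_1,\dots,X_r)$ with the following two properties.
\begin{enumerate}
\item $w(X_j)\geq0$ for all $j$, and $w(F_i(X_1,\dots,X_r,1))\geq m_0$ for all $i$.
\item There are residual parameters $t_1,\dots,t_r$ for $w$ with
$$\prod_{j=1}^r\deg t_j\leq n^{5n\log n}.$$
\end{enumerate}
\end{named}

\subsection{Proof of the Boundedness Theorem}
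Put $m=(2n-1)m_0$ and $\varepsilon=1/(2n)$. We construct a boundary by repeated addition. At each stage, $Z$, $w$ and $P_D$ refer to the boundary obtained so far.

\subsubsection{Imposing the congruences}
Start with the empty boundary. As long as $w(F_i)<d_im$ for some $i$, add the form $\pi^{-w(F_i)}F_i$. Its threshold lies in $(0,1]$, by \eqref{EqNull} and Lemma \ref{LemmaOneEquation}. This step raises $w(F_i)$ by at least $1$ and the degree by at most $d_i$, and it lowers no value of $w$. We reach a boundary with $w(F_i)\geq d_im$ for all $i$, of degree at most $m\sum d_i^2=mr$.

\subsubsection{Adding determinants}
As long as there is a $D$ such that $\lambda(P_D)\deg P_D<\varepsilon$, add $P_D$. This is possible by Lemma \ref{LemmaDetPositive}. Each such step makes the center strictly smaller. Indeed, otherwise $\Lambda_D$ would not change, and the new boundary would contradict Lemma \ref{LemmaDetPositive}. After $j$ steps, Lemma \ref{LemmaCodim} therefore gives
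$$ j\ \leq\ \codim Z\ \leq\ \deg\Delta\ \leq\ mr+j\varepsilon. $$
So $j\leq mr/(1-\varepsilon)$, and the process stops. The final boundary satisfies
\begin{equation} \label{EqFinal}
\codim Z\leq\frac{mr}{1-\varepsilon}=n(m-m_0),\qquad
\lambda(P_D)\,D\mu_D\geq\varepsilon\ \text{ for all }D\geq1 .
\end{equation}

\subsubsection{The split valuation}
Permute the variables so that $e_0=w(x_n)$ is the least of the $w(x_i)$. Then $Z\subset\pi^{e_0}\bO^n$, so $ne_0\leq\codim Z$ and $e_0\leq m-m_0$. Put $X_j=x_j/x_n$ and restrict $w$ to $K(X)$. Property (1) holds, because
$$w(F_i(X,1))=w(F_i)-d_ie_0\geq d_im_0 .$$

Let $\kappa$ be the residue field. Let $S_D\subset\kappa$ consist of the residues of the polynomials $f\in K[X]$ with $\deg f\leq D$ and $w(f)\geq0$. Put $\ell=\pi^{-e_0}x_n$. Since $\Lambda_D$ has a basis over $K$, division by $\ell^D$ induces isomorphisms $R_D\cong\kb\otimes_kS_D$, compatible with products. Hence $\kb\otimes_k\bigcup_DS_D$ is an integral domain. As $\kappa$ is the field of fractions of $\bigcup_DS_D$, the valuation $w$ is split.

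\subsubsection{Estimating transcendence degrees}
Put $\gamma=2n^3$. Let $D\geq1$, and let $j$ be the transcendence degree of $k(S_D)$ over $k$. We claim that
\begin{equation} \label{EqHilbert}
\binom{D+r}{r}\leq\binom{\gamma D+j}{j}.
\end{equation}
Suppose not. Let $D'\geq D$, and let $Y$ be the variety of Lemma \ref{LemmaDetUpper} for the degree $D'$. The open subset $\bar\ell\neq0$ of $Y$ dominates the $j$-dimensional variety $\Spec\kb[S_D]$. Let $y$ be a closed point mapping to a smooth point. Vanishing to order $\gamma D+1$ at that smooth point imposes at most $\binom{\gamma D+j}{j}$ linear conditions on $\kb\otimes_kS_D$. So some nonzero $g\in R_D$ vanishes to order at least $\gamma D+1$ at $y$.

The subspaces $g^iR_{D'-iD}$, for $0\leq i\leq D'/D$, filter $R_{D'}$ and have dimensions $\mu_{D'-iD}$. For a basis adapted to this filtration, the orders of vanishing at $y$ add up to at least
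$$ \Sigma=(\gamma D+1)\sum_{1\leq i\leq D'/D}\mu_{D'-iD}. $$
When $D'\to\infty$, the last sum is asymptotic to $D'\mu_{D'}/(nD)$. By Lemma \ref{LemmaDetUpper},
$$ \limsup_{D'\to\infty}\lambda(P_{D'})\,D'\mu_{D'}\ \leq\ \frac{n^2D}{\gamma D+1}\ <\ \varepsilon . $$
This contradicts \eqref{EqFinal}, and proves \eqref{EqHilbert}.

\subsubsection{Choosing the residual parameters}
The right side of \eqref{EqHilbert} is at most $\gamma^j\binom{D+j}{j}$. If $j<r$ we obtain
$$ (D/r)^{r-j}<\prod_{i=j+1}^r\frac{D+i}{i}\leq\gamma^j, $$
that is, $D<r\gamma^{j/(r-j)}$. This bound increases with $j$. So for each $j=0,\dots,r-1$, the field $k(S_D)$ has transcendence degree larger than $j$ when $D=\lceil r\gamma^{j/(r-j)}\rceil$. We can therefore choose residual parameters one after the other, with $\deg t_{j+1}\leq n\gamma^{j/(r-j)}$. Finally $\gamma\leq n^4$ and
$$\sum_{j=0}^{r-1}\frac{j}{r-j}=r\left(\frac12+\dots+\frac1r\right)\leq r\log r .$$
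Hence $\prod\deg t_j\leq n^{r+4r\log r}\leq n^{5n\log n}$, which is property (2). $\square$

\section{The Lifting Theorem} \label{SectionLifting}

\begin{named}{Lifting Theorem} \label{TheoremLifting}
Let $w$ be a split valuation on the field $K(X_1,\dots,X_r)$, where $r\geq1$, with residual parameters $t_1,\dots,t_r$. Let $f_1,\dots,f_l\in K[X]$ satisfy $w(f_i)\geq0$. Let $\delta$ be an integer with
$$ \delta\geq\max\Big(15,\ 2r^2,\ r+l,\ \max_i\deg f_i,\ \prod_j\deg t_j\Big). $$
If $q>\delta^{18}$, then there is a point of $K^r$ at which all $f_i$ take values in $O$.
\end{named}

\subsection{Results used in the proof}
We need the following three theorems.
\begin{description}
\item[a] (Perron \cite[Satz 57]{Perron}.) Nonconstant polynomials $g_1,\dots,g_{r+1}$ in $r$ variables over a field satisfy a nontrivial polynomial relation in which each monomial $\prod g_i^{\alpha_i}$ has $\sum\alpha_i\deg g_i\leq\prod\deg g_i$.
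\item[b] (Khovanskii \cite{Khovanskii}.) Let $A\subset\R^r$ be a finite set which contains $0$ and generates a lattice $\Gamma$ of rank $r$, and let $\Pi$ be its convex hull. The number of elements of the $j$-fold sum $A+\dots+A$ is asymptotic to $j^r\vol(\Pi)/\covol(\Gamma)$ as $j\to\infty$.
\item[c] (Cafure and Matera \cite[Theorem 5.2 and Lemma 2.1]{CafureMatera}.) An absolutely irreducible hypersurface of degree $b$ in $\A^{r+1}_k$ has at least
$$q^r-(b-1)(b-2)q^{r-1/2}-5b^{13/3}q^{r-1}$$
rational points. An affine algebraic set over $k$ of dimension $j$, whose components have total degree $b$, has at most $bq^j$ rational points.
\end{description}

\subsection{Proof of the Lifting Theorem}
Let $O_w$ be the valuation ring of $w$, and $\kappa$ its residue field. The restriction of $w$ to $K(t)=K(t_1,\dots,t_r)$ is the Gauss valuation, with ring $V=O[t]_{(\pi)}$. We write $T=(T_1,\dots,T_r)$ for indeterminates corresponding to $t$.

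\subsubsection{Consequences of Perron's theorem} \label{StepPerron}
Let $f\in K[X]$ have degree at most $b$, where $b\geq1$. By \textbf{a}, the irreducible relation between $t_1,\dots,t_r,f$ has total degree at most $\delta b$, and degree at most $\delta$ in $f$. Some linear form $\theta$ in $X$ generates $K(X)$ over $K(t)$. Hence
$$ [\kappa:k(\bar t\,)]\leq N:=[K(X):K(t)]\leq\delta . $$
Moreover the trace $\Tr(f)\in K(t)$ is a quotient of polynomials in $t$ of degree at most $\delta b$. If $w(f)\geq0$, we can scale the relation to be primitive and reduce it. This gives a nontrivial relation over $k$ between $\bar t$ and $\bar f$, of degree at most $\delta b$.

\subsubsection{A generically smooth model} \label{StepModel}
Put $D=\delta^2$, and let $\Lambda$ consist of the $f\in K[X]$ with $\deg f\leq D$ and $w(f)\geq0$. Since $K$ is complete, $\Lambda$ is a free $O$-module of rank $\binom{D+r}{r}$. Its image $S\subset\kappa$ is isomorphic to $\Lambda/\pi\Lambda$. We show that
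\begin{equation} \label{EqLocalization}
\text{$O_w$ is the localization of $O[\Lambda]$ at the prime $\{w>0\}$.}
\end{equation}

Extend the lexicographic monomial valuation of $\kb(\bar t_1,\dots,\bar t_r)$ to a valuation $\nu$ on the finite extension $\kb\otimes_k\kappa$. Its values lie in $\Q^r$, and its residue field is $\kb$. So it takes exactly $j$ values on the nonzero elements of a $j$-dimensional subspace. Let $A$ be its set of values on the nonzero elements of $\kb\otimes_kS$, and define $\Gamma$ and $\Pi$ as in \textbf{b}.

The space $S$ contains $1$, $\bar t_i$ and $\bar t_i^{\,\delta}$. Hence $\Gamma\supset\Z^r$, and $(r/\delta)\Pi$ contains the unit cube. There are $1/\covol(\Gamma)$ cosets of $\Z^r$ in $\Gamma$. The translates of $[0,1)^r$ by the elements of $A$ in one coset are disjoint, and lie in $(1+r/\delta)\Pi$. Since $\delta\geq2r^2$, we get
$$ \frac{D^r}{r!}<\#A\leq\Big(1+\frac r\delta\Big)^r\frac{\vol(\Pi)}{\covol(\Gamma)}<2\,\frac{\vol(\Pi)}{\covol(\Gamma)} . $$
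Write $S^j$ and $\Lambda^j$ for the spans of the $j$-fold products. All sums of $j$ elements of $A$ are values of $\nu$ on $\kb\otimes_kS^j$. So \textbf{b} gives
\begin{equation} \label{EqHalf}
\liminf_{j\to\infty}\frac{\dim_kS^j}{j^r/r!}>\frac{D^r}{2}.
\end{equation}

Let $\cX=\Proj\bigoplus_j\Lambda^j$. As $\Lambda^j$ is free of rank $\binom{jD+r}{r}$, the special fiber of $\cX$ has dimension $r$ and degree $D^r$. It contains the integral closed subscheme $E=\Proj\bigoplus_jS^j$. By \eqref{EqHalf}, $E$ has dimension $r$ and degree larger than $D^r/2$. It is therefore a component of multiplicity one. So the local ring of $\cX$ at the generic point of $E$ has maximal ideal $(\pi)$, and is a discrete valuation ring of $K(X)$. This ring is the localization in \eqref{EqLocalization}, and $O_w$ dominates it. Hence they are equal.

\subsubsection{Choosing few generators}
We claim that there are elements $u_1,\dots,u_e\in\Lambda$, with $e\leq3\delta$, which include all $f_i$ and all $\pi^{-w(X_j)}X_j$, and for which the localization $B$ of $O[t,u]$ at $\{w>0\}$ equals $O_w$.

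Start with the $r+l$ prescribed elements. By \eqref{EqLocalization}, after adjoining at most $N$ others, the residue field of $B$ is $\kappa$. A valuation ring $O'\neq O_w$ of $K(X)$ which dominates $B$ lies above $V$, so there are at most $N-1$ of these. Such an $O'$ induces an embedding $\iota$ of $\kappa$ in its residue field. If every $f\in\Lambda$ belonged to $O'$ and had residue $\iota(\bar f)$, then $O'$ would dominate $O_w$ by \eqref{EqLocalization}, which is impossible. Adjoin an $f\in\Lambda$ for which this fails. Then $O'$ does not dominate the new ring $B$.

After at most $N-1$ such steps, $O_w$ is the only valuation ring of $K(X)$ dominating $B$. It is then the integral closure of $B$, and it is finite over $B$ because $B$ is excellent. Since $O_w=B+\pi O_w$, Nakayama's Lemma gives $B=O_w$.

\subsubsection{Equations of small degree}
Let $\mathfrak{a}\subset V[U_1,\dots,U_e]$ be the ideal of relations among the $u_i$. It is generated by its elements of degree at most $N$. Indeed, the closure in $\PP^e_V$ of the point $\Spec K(X)$ with coordinates $(1:u_1:\dots:u_e)$ is finite and flat of degree $N$ over $V$. Its ideal sheaf $\cI$ is flat over $V$, and restricts on the closed fiber to the ideal sheaf of a scheme of length $N$. The latter sheaf is $N$-regular, so its $N$-th twist is globally generated and has no higher cohomology \cite[Lecture 14]{Mumford}. By base change, $\cI(N)$ is globally generated.

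The monomials $u^\alpha$ with $|\alpha|\leq N$ span a free $V$-module of some rank $j\leq N$. By Nakayama's Lemma, $j$ of them form a basis. The relations expressing the other monomials in this basis generate $\mathfrak{a}$. Each of them is the unique linear relation over $K(t)$, up to a scalar, among $j+1$ monomials. It is thus given by the kernel of the matrix $(\Tr(\theta^iu^\alpha))$, where $0\leq i<N$ and $u^\alpha$ runs over these $j+1$ monomials. This matrix has rank $j$.

Since $\deg(\theta^iu^\alpha)\leq2\delta^3$, the entries are quotients of polynomials in $t$ of degree at most $2\delta^4$, by \ref{StepPerron}. Select $j$ independent rows, clear the denominators in each, and apply Cramer's rule. We get a kernel vector of polynomials of degree at most $2j(j+1)\delta^4\leq4\delta^6$. After scaling by a power of $\pi$, it differs from the original relation by a unit of $V$. So $\mathfrak{a}$ is generated by polynomials $G\in O[T,U]$ of total degree at most $5\delta^6$.

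Let $\mathfrak{p}$ be the kernel of the map $k[T,U]\to\kappa$ given by $(\bar t,\bar u)$. It has height $e$. Because $B/\pi B=\kappa$, the reductions of the polynomials $G$ generate the maximal ideal of $k[T,U]_{\mathfrak{p}}$. As $k$ is perfect, there are $G_1,\dots,G_e$ among them whose jacobian matrix has an $e\times e$ minor not vanishing at $\mathfrak{p}$. Let $J\in K[X]$ be the value of this minor at $(t,u)$. Then
$$ w(J)=0,\qquad \deg J\leq3\delta\cdot5\delta^6\cdot\delta^2\leq\delta^{10}. $$

\subsubsection{A rational point of the special fiber}
We construct a homomorphism of $k$-algebras
$$\chi:k[\bar t,\bar u,\bar J^{-1}]\to k.$$
Let $p^a\leq N$ be the inseparable degree of $\kappa$ over $k(\bar t\,)$. The field $\kappa'=k(\bar t,\bar u_1^{p^a},\dots,\bar u_e^{p^a})$ is separable over $k(\bar t\,)$, of degree at most $N$. As $q>N$, the space $k^e$ is not a union of $N$ proper subspaces. So some $k$-linear combination $\vartheta$ of the $\bar u_i^{p^a}$ generates $\kappa'$ over $k(\bar t\,)$. It is the residue of a polynomial of degree at most $\delta^3$. By \ref{StepPerron}, the irreducible relation $Q\in k[T,\Theta]$ between $\bar t$ and $\vartheta$ has degree at most $\delta^4$. It is absolutely irreducible because $w$ is split, and $\partial Q/\partial\Theta\neq0$.

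Apply \ref{StepPerron} to the $u_i$ and to $J$. Multiplying the leading coefficients of the resulting equations for $\bar u_i$ and $\bar J^{-1}$, we get a nonzero $\beta\in k[T]$, of degree at most $3\delta^4+\delta^{11}$, such that these elements are integral over $k[\bar t,\beta(\bar t\,)^{-1}]$. The polynomial $\beta\,\partial Q/\partial\Theta$ is prime to $Q$ and has degree at most $2\delta^{11}$. By \textbf{c} and B\'ezout's inequality, the number of rational points of $Q=0$ at which it does not vanish is at least
$$ q^r-\delta^8q^{r-1/2}-(5\delta^{52/3}+2\delta^{15})q^{r-1}
> q^r\left(1-\delta^{-1}-5\delta^{-2/3}-2\delta^{-3}\right). $$
This is positive for $\delta\geq15$.

Let $y$ be such a point. The local ring of the hypersurface at $y$ is regular, hence integrally closed in $\kappa'$, and $\beta$ is a unit in it. So it contains $f^{p^a}$ for every $f\in k[\bar t,\bar u,\bar J^{-1}]$. We define $\chi(f)$ to be the $p^a$-th root in $k$ of the value of $f^{p^a}$ at $y$.

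\subsubsection{Applying Hensel's Lemma}
View $\chi$ as a $k$-rational point of $\Spec O[t,u]\subset\A_O^{r+e}$. Since $\chi(\bar J)\neq0$, the scheme $G_1=\dots=G_e=0$ is smooth over $O$ at $\chi$, and its local ring there is a domain of dimension $r+1$. This ring maps onto the local ring of $O[t,u]$ at $\chi$. The latter has dimension at least $r+1$, because $\chi$ is a closed point of the spectrum of $k[\bar t,\bar u]$, an $r$-dimensional domain which is a proper quotient of the domain $O[t,u]$. So the two local rings coincide, and $\Spec O[t,u]$ is smooth over $O$ at $\chi$.

By Hensel's Lemma, $\chi$ lifts to a homomorphism of $O$-algebras $O[t,u]\to O$. As $K[t,u]=K[X]$, this is evaluation at a point of $K^r$. The $f_i$ are among the $u_j$, so their values at this point lie in $O$. $\square$

\section{Zeros of forms} \label{SectionZeros}

\subsection{Proof of Theorem \ref{TheoremSystems}}
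We may assume that the forms $F_1,\dots,F_l$ have coefficients in $O$ and exactly $n$ variables. If $n=2$ there is a single linear form and the result is trivial, so let $n\geq3$.

Let $m_0\geq1$, and take $w$ as in the Boundedness Theorem. Put $\delta=\lfloor n^{5n\log n}\rfloor$, so that $\delta^{18}\leq\exp(90\,n(\log n)^2)<q$. With this $\delta$, the Lifting Theorem applies to the list of at most $2r$ polynomials $X_j$ and $\pi^{-m_0}F_i(X,1)$. It yields a vector in $O^n$, with one coordinate equal to $1$, at which all $F_i$ are divisible by $\pi^{m_0}$. Since $m_0$ is arbitrary and $O^n\setminus\pi O^n$ is compact, the forms have a nontrivial common zero. $\square$

\subsection{Proofs of Theorem \ref{TheoremForms} and Corollary \ref{CorollaryExtensions}}
The quotient of $90(d^2+1)(\log(d^2+1))^2$ by $d^2(\log d)^2$ decreases with $d$, and is less than $400$ at $d=4$. This gives the theorem. For the corollary, apply Theorem \ref{TheoremSystems} over the extension field, and note that $130\log2>90$. $\square$

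\begin{remark} \label{RemarkLimits} \rm
One would like to replace the bound in Theorem \ref{TheoremForms} by a polynomial in $d$. We have not been able to do this, nor to show that it is impossible. Any substantial gain in the exponent would already be of interest for quadratic forms. Indeed, suppose that $l=j^2$ quadratic forms in $4l+1$ variables have no nontrivial common zero. Substituting them in the reduced norm of a central division algebra of degree $j$ gives a form of degree $d=2j$, in $d^2+1$ variables, without nontrivial zeros. So a bound $\exp(o(d^2\log d))$ in Theorem \ref{TheoremForms} would improve on the bound $(2l)^l$ of \cite{HB-quadratic}.

For given $d$, our results leave only finitely many possibilities for the residue field of a $p$-adic field over which Artin's conjecture fails in degree $d$. They do not bound its ramification index, and we do not know whether there are only finitely many such fields.
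\end{remark}

\begin{thebibliography}{99}

\bibitem{AberbachEnescu} I. Aberbach and F. Enescu. The structure of F-pure rings. \emph{Math. Z.}, 250:791--806, 2005.

\bibitem{AxKochen} J. Ax and S. Kochen. Diophantine problems over local fields. I. \emph{Amer. J. Math.}, 87:605--630, 1965.

\bibitem{BD} A. Beilinson and V. Drinfeld. \emph{Chiral algebras}. Amer. Math. Soc. Colloq. Publ. 51, 2004.

\bibitem{BeneishKeyes} L. Beneish and C. Keyes. Effective Bertini theorems and zeros of $p$-adic forms of degrees 7 and 11. arXiv:2508.20192, 2025.

\bibitem{BirchLewis} B. J. Birch and D. J. Lewis. $\mathfrak{p}$-adic forms. \emph{J. Indian Math. Soc. (N.S.)}, 23:11--32, 1959.

\bibitem{BombieriPila} E. Bombieri and J. Pila. The number of integral points on arcs and ovals. \emph{Duke Math. J.}, 59:337--357, 1989.

\bibitem{Brown} S. S. Brown. Bounds on transfer principles for algebraically closed and complete discretely valued fields. \emph{Mem. Amer. Math. Soc.}, 15(204), 1978.

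\bibitem{CafureMatera} A. Cafure and G. Matera. Improved explicit estimates on the number of solutions of equations over a finite field. \emph{Finite Fields Appl.}, 12:155--185, 2006.

\bibitem{Denef} J. Denef. Geometric proofs of theorems of Ax-Kochen and Er\v{s}ov. \emph{Amer. J. Math.}, 138:181--199, 2016.

\bibitem{FF} L. Fargues and J.-M. Fontaine. Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique. \emph{Ast\'erisque}, 406, 2018.

\bibitem{FujitaOdaka} K. Fujita and Y. Odaka. On the K-stability of Fano varieties and anticanonical divisors. \emph{Tohoku Math. J.}, 70:511--521, 2018.

\bibitem{Greenberg} M. J. Greenberg. Schemata over local rings. \emph{Ann. of Math.}, 73:624--648, 1961.

\bibitem{HB-survey} D. R. Heath-Brown. Artin's conjecture on zeros of $p$-adic forms. arXiv:1002.3754, 2010.

\bibitem{HB-quadratic} D. R. Heath-Brown. Zeros of systems of $\mathfrak{p}$-adic quadratic forms. \emph{Compos. Math.}, 146:271--287, 2010.

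\bibitem{Jiang} C. Jiang. Boundedness of $\Q$-Fano varieties with degrees and alpha-invariants bounded from below. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 53:1235--1248, 2020.

\bibitem{KatoKuzumaki} K. Kato and T. Kuzumaki. The dimension of fields and algebraic $K$-theory. \emph{J. Number Theory}, 24:229--244, 1986.

\bibitem{Kawamata} Y. Kawamata. On Fujita's freeness conjecture for 3-folds and 4-folds. \emph{Math. Ann.}, 308:491--505, 1997.

\bibitem{Khovanskii} A. G. Khovanskii. Newton polyhedron, Hilbert polynomial, and sums of finite sets. \emph{Funct. Anal. Appl.}, 26:276--281, 1992.

\bibitem{Kollar} J. Koll\'ar. A conjecture of Ax and degenerations of Fano varieties. \emph{Israel J. Math.}, 162:235--251, 2007.

\bibitem{LaxtonLewis} R. R. Laxton and D. J. Lewis. Forms of degrees 7 and 11 over $\mathfrak{p}$-adic fields. In \emph{Proc. Sympos. Pure Math.} VIII, pages 16--21. Amer. Math. Soc., 1965.

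\bibitem{Mumford} D. Mumford. \emph{Lectures on curves on an algebraic surface}. Ann. of Math. Studies 59, Princeton, 1966.

\bibitem{Mustata} M. Musta\c{t}\u{a}. Singularities of pairs via jet schemes. \emph{J. Amer. Math. Soc.}, 15:599--615, 2002.

\bibitem{Okounkov} A. Okounkov. Brunn-Minkowski inequality for multiplicities. \emph{Invent. Math.}, 125:405--411, 1996.

\bibitem{Perron} O. Perron. \emph{Algebra I: Die Grundlagen}. De Gruyter, Berlin, 1927.

\bibitem{Terjanian} G. Terjanian. Un contre-exemple \`a une conjecture d'Artin. \emph{C. R. Acad. Sci. Paris S\'er. A-B}, 262:A612, 1966.

\end{thebibliography}

\end{document}
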